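\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,citecolor=magenta,linkcolor=blue]{hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{problem}[thm]{Problem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\heat}{(\partial_t-\Delta)}

\begin{document}
\title[Convex ancient solutions in hyperbolic space]{Convex ancient solutions of the mean curvature flow in hyperbolic space}
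\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the static convex ancient solutions of the mean curvature flow in hyperbolic space correspond one-to-one to the closed convex proper subsets of Euclidean space with the origin in their interior. This also classifies the compact h-convex ancient solutions. In the hyperbolic plane we classify all compact convex ancient solutions, which correspond to the nonzero finite measures without atoms on the ideal boundary.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:1}

Let $\Om_t\subsetneq\HH^{n+1}$, $n\geq 1$, be closed connected domains whose boundaries $M_t=\partial\Om_t$ form a smooth, properly embedded family of hypersurfaces. They solve the mean curvature flow if
\begin{align}\label{MCF}
\frac{\partial}{\partial t}X=-H\nu,
\end{align}
where $\nu$ is the outward unit normal and $H=\ka_1+\cdots+\ka_n$ is the sum of the principal curvatures. The solution is {\em ancient} if it is defined on an interval $(-\infty,T)$. It is {\em compact}, or {\em convex}, if every $\Om_t$ has this property. We identify two ancient solutions that agree for all sufficiently negative $t$. For $n=1$, the flow \eqref{MCF} is the curve shortening flow.

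In the Euclidean plane, the compact convex ancient solutions were determined by Daskalopoulos, Hamilton and Sesum.

\begin{thmA}\cite{DHS10}
A compact convex ancient solution of the curve shortening flow in $\R^2$ is a shrinking circle or an Angenent oval.
\end{thmA}

Bourni, Langford and Tinaglia \cite{BLT20} extended this classification to noncompact solutions. For results in higher dimensions, see Wang \cite{Wang11}, Brendle and Choi \cite{BC19}, and Angenent, Daskalopoulos and Sesum \cite{ADS20}. Huisken and Sinestrari \cite{HS15} showed that a compact convex ancient solution in $\R^{n+1}$, $n\geq2$, is a shrinking sphere if its principal curvatures are uniformly pinched, or if the ratio of its outer and inner radii is bounded. In the sphere, convexity alone is enough. This is due to Bryan and Louie for curves, and to Bryan, Ivaki and Scheuer for hypersurfaces (see also \cite{HS15}).

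\begin{thmB}\cite{BL16,BIS16}
A closed, embedded, convex ancient solution of the mean curvature flow in $\Sph^{n+1}$ is an equator or a shrinking geodesic sphere.
\end{thmB}

Much less is known in hyperbolic space. The forward behaviour of \eqref{MCF} was studied by Huisken \cite{Hui86} and by Andrews and Chen \cite{AC17}. Lei, Xu and Zhao \cite{LXZ21} characterized the shrinking spheres among ancient solutions by a pointwise pinching condition. The solitons in $\HH^2$ were described by da Silva and Tenenblat \cite{dST22} and by Woolgar and Xie \cite{WX22}. To our knowledge, the following problem has remained open, even for closed curves and for closed h-convex\footnote{A hypersurface in $\HH^{n+1}$ is {\em h-convex} if all its principal curvatures are at least $1$.} hypersurfaces.

\begin{problem}\label{problem}
Classify the convex ancient solutions of the mean curvature flow in $\HH^{n+1}$.
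\end{problem}

Fix an origin $o\in\HH^{n+1}$ and let $r$ be the distance to $o$. Write $\la=\sinh r$, $\la'=\cosh r$ and $u=\langle\la\partial_r,\nu\rangle$. Following Hu and Li \cite{HL22}, we call a domain, or its boundary, {\em static convex} if the second fundamental form satisfies
\begin{align*}
h_{ij}\geq\frac{u}{\la'}g_{ij}>0.
\end{align*}
The notion goes back to Brendle and Wang \cite{BW14}. Static convex domains are convex, and a compact h-convex domain is static convex with respect to each of its interior points. Hu and Li discovered that the tensor maximum principle applies to $h_{ij}-\frac{u}{\la'}g_{ij}$ along a class of locally constrained flows. The following is one case of their result.

\begin{thmC}\cite{HL22}
A closed static convex hypersurface in $\HH^{n+1}$ stays static convex under the flow $\partial_tX=\big(1-\frac{uH}{n\la'}\big)\nu$.
\end{thmC}

They used this to prove weighted geometric inequalities. Here we apply their idea to Problem \ref{problem}.

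\subsection{Main results}
Let $\pi:\HH^{n+1}\to\R^{n+1}$ be the diffeomorphism given in polar coordinates by $\pi(r,\theta)=\sinh r\,\theta$. To a solution of \eqref{MCF} we associate the sets
\begin{align}\label{def-Kt}
K_t=e^{nt}\pi(\Om_t)\subset\R^{n+1}.
\end{align}
The normal velocity of $\partial K_t$ is a positive multiple of $\frac{nu}{\la'}-H$. Static convexity therefore makes the sets $K_t$ decrease in time, and it also makes them convex. Our first result says that their limit as $t\to-\infty$ is a complete invariant. No compactness or curvature bound is assumed.

\begin{thm}\label{thm-static}
Let $n\geq1$. For an ancient solution of \eqref{MCF} consisting of static convex domains, put $K=\overline{\bigcup_tK_t}$. This defines a bijection from the static convex ancient solutions onto the closed convex sets $K\subsetneq\R^{n+1}$ with $0\in\inte K$. There is a constant $C=C(K)$ such that
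\begin{align}\label{rate}
(1-Ce^{nt/2})K\subset K_t\subset K
\end{align}
for all sufficiently negative $t$. The solution is compact if and only if $K$ is bounded.
\end{thm}

We call $K$ the {\em limit set} of the solution. The h-convex solutions can be recognized from their limit sets.

\begin{thm}\label{thm-hconvex}
Every compact h-convex ancient solution of \eqref{MCF} is static convex for all sufficiently negative $t$. The solution with a bounded limit set $K$ is h-convex if and only if $K$ is an intersection of solid paraboloids with focus at the origin, that is, of sets
\begin{align}\label{paraboloid}
\{y\in\R^{n+1}:|y|-\langle y,\omega\rangle\leq c\},\qquad\omega\in\Sph^n,\quad c>0.
\end{align}
\end{thm}

\begin{rem}
\begin{enumerate}[(i)]
\item Shrinking spheres correspond to ellipsoids of revolution with a focus at the origin, horospheres to the paraboloids \eqref{paraboloid}, and equidistant hypersurfaces to half-spaces. A translation in time dilates $K$.
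\item Every compact solution in Theorem \ref{thm-static} is uniformly pinched as $t\to-\infty$, and the difference of its outer and inner radii stays bounded (Remark \ref{rem-pinching}). So the two criteria of Huisken and Sinestrari quoted above fail in hyperbolic space.
\end{enumerate}
\end{rem}

In the hyperbolic plane we can drop static convexity, and we obtain the counterpart of Theorems A and B. Let $\overline{\HH}{}^2=\HH^2\cup\Sph^1$ be the compactification by the ideal boundary.

\begin{thm}\label{thm-plane}
Let $\Om_t$, $t\in(-\infty,T)$, be a compact convex ancient solution of the curve shortening flow in $\HH^2$, with $T$ maximal. As $t\to-\infty$, the measures
\begin{align}\label{def-mt}
m_t=e^t\operatorname{Area}|_{\Om_t}
\end{align}
converge weakly on $\overline{\HH}{}^2$ to a measure $m$ on $\Sph^1$. This defines a bijection from the compact convex ancient solutions onto the nonzero finite Borel measures on $\Sph^1$ without atoms. Moreover $m(\Sph^1)=2\pi e^T$, and $\bigcup_t\Om_t$ is the interior of the convex hull of the support of $m$.
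\end{thm}

\begin{rem}
\begin{enumerate}[(i)]
\item Up to isometries and time translations, these solutions are thus parametrized by the nonatomic probability measures on $\Sph^1$ modulo M\"obius transformations. Shrinking circles give the visual measures. The static convex solution with bounded limit set $K$ gives $\psi\,d\theta$, where $\psi$ is the radial function of $K$.
\item We do not treat solutions that are convex but not static convex when $n\geq2$, nor the noncompact ones of this kind when $n=1$.
\item Non-round asymptotics in hyperbolic space are familiar from the inverse mean curvature flow \cite{HW15}. Theorem \ref{thm-plane} resembles the results of Topping and Yin \cite{TY21} on Ricci flows starting from nonatomic measures. Its proof applies the maximum principle to enclosed areas, a method used for Euclidean curves by Andrews and Bryan \cite{AB11} and by Sobnack and Topping \cite{ST26}.
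\end{enumerate}
\end{rem}

The rest of the paper is arranged as follows. In \S\ref{sec:2} we recall the projection $\pi$ and the avoidance principle, and in \S\ref{sec:3} we compute the evolution equations. In \S\ref{sec:4} we adapt the argument of Hu and Li to the flow \eqref{MCF}. In \S\ref{sec:5} we prove a curvature estimate and a compactness result. Theorems \ref{thm-static} and \ref{thm-hconvex} are proved in \S\ref{sec:6}, and Theorem \ref{thm-plane} in \S\ref{sec:7}.

\section{Preliminaries}\label{sec:2}

\subsection{Hypersurfaces in hyperbolic space}
We realize $\HH^{n+1}$ as the upper unit hyperboloid in Minkowski space $\R^{n+1,1}$, with $o=(0,1)$. A point is then $X=(Y,\la')$, where $Y=\pi(X)$ and $\la'=\sqrt{1+|Y|^2}$. We denote closed geodesic balls by $B(p,\rho)$, and closed Euclidean balls about the origin by $\B_s$.

Along a hypersurface, the last coordinate of $\nu$ is $u$, and $|u|<\la'$. The Gauss and Weingarten formulas read $\nabla_i\nabla_jX=g_{ij}X-h_{ij}\nu$ and $\nabla_i\nu=h_i^k\nabla_kX$. Together with the Codazzi equations, they give
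\begin{align}\label{basic}
\Delta\la'=n\la'-Hu,\qquad\nabla_iu=h_i^k\nabla_k\la',\qquad\Delta u=\langle\nabla H,\nabla\la'\rangle+H\la'-|A|^2u,
\end{align}
where $|A|^2=\sum_i\ka_i^2$. We will work with the tensor
\begin{align*}
S_{ij}=\la'h_{ij}-ug_{ij}.
\end{align*}

\subsection{The projection}
The next lemma is known, see Xu \cite{Xu26} and Bi and Hu \cite{BH26}. We give the short proof to fix notation.

\begin{lem}\label{lem-proj}
Let $\Om$ be a closed connected domain with smooth boundary $M$. Then $S_{ij}\geq0$ on $M$ if and only if $\pi(\Om)$ is convex. If this holds and $\B_s\subset\pi(\Om)$, then $u/\la'\geq s/\sqrt{1+s^2}$ on $M$. Hence $\Om$ is static convex if and only if $\pi(\Om)$ is convex and $0\in\inte\pi(\Om)$.
\end{lem}
\begin{proof}
The last coordinate of $N=\nu-\frac{u}{\la'}X$ vanishes, so we regard $N$ as a vector in $\R^{n+1}$. It is orthogonal to each $\nabla_iY$, and $\langle d\pi(\nu),N\rangle=1$. Thus $N$ is an outward normal of $\pi(M)$, and
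\begin{align}\label{proj}
|N|^2=1-\frac{u^2}{\la'^2},\qquad\langle Y,N\rangle=\frac{u}{\la'},\qquad-\langle\nabla_i\nabla_jY,N\rangle=\frac{S_{ij}}{\la'}.
\end{align}
A closed, connected, locally convex subset of $\R^{n+1}$ is convex, so the last identity proves the first assertion. The support function of $\pi(\Om)$ in the direction $N/|N|$ is $u/\sqrt{\la'^2-u^2}$, which proves the others.
\end{proof}

\subsection{The avoidance principle}
The geodesic balls
\begin{align}\label{balls}
D_t=\{X:\cosh d(p,X)\leq ce^{-nt}\},\qquad e^{nt}<c,
\end{align}
solve \eqref{MCF}. By the usual avoidance principle, a compact solution that lies in the interior of another solution at one time continues to do so while both exist. For two noncompact solutions we use the following special case of a theorem of White \cite{Whi24}.

\begin{thm}[\cite{Whi24}]\label{thm-white}
Two weak set flows in $\HH^{n+1}$ that are a positive distance apart at one time are disjoint at all later times.
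\end{thm}

A weak set flow is a closed subset of spacetime that avoids every closed smooth solution from which it is initially disjoint. If $\Om_t$ solves \eqref{MCF}, then both $\Om_t$ and $\HH^{n+1}\setminus\inte\Om_t$ are weak set flows.

\section{Evolution equations}\label{sec:3}

\begin{lem}\label{lem-evol}
Along the flow \eqref{MCF}, we have
\begin{align}
\heat\la'&=-n\la',\label{ev-la}\\
\heat u&=|A|^2u-2H\la',\label{ev-u}\\
\heat h_i^j&=(|A|^2+n)h_i^j-2H\delta_i^j,\label{ev-h}\\
\heat H&=(|A|^2-n)H,\label{ev-H}\\
\heat S_i^j&=|A|^2S_i^j-2\nabla^k\la'\,\nabla_kh_i^j.\label{ev-S}
\end{align}
\end{lem}
\begin{proof}
In $\R^{n+1,1}$ we have $\partial_tX=-H\nu$ and $\partial_t\nu=\nabla H-HX$. Taking last coordinates and using \eqref{basic}, we obtain \eqref{ev-la} and \eqref{ev-u}. The variation of the Weingarten map and Simons' identity are
\begin{align*}
\partial_th_i^j&=\nabla^j\nabla_iH+H\big((h^2)_i^j-\delta_i^j\big),\\
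\nabla^j\nabla_iH&=\Delta h_i^j+(|A|^2+n)h_i^j-H\big((h^2)_i^j+\delta_i^j\big).
\end{align*}
They give \eqref{ev-h}, whose trace is \eqref{ev-H}. Finally,
\begin{align*}
\heat S_i^j={}&\la'\big((|A|^2+n)h_i^j-2H\delta_i^j\big)-n\la'h_i^j-2\nabla^k\la'\,\nabla_kh_i^j-\big(|A|^2u-2H\la'\big)\delta_i^j,
\end{align*}
which simplifies to \eqref{ev-S}.
\end{proof}

\section{Preservation of static convexity}\label{sec:4}

For $n\geq2$, the term $-2H\delta_i^j$ in \eqref{ev-h} obstructs the preservation of convexity. In \eqref{ev-S} it has been replaced by a gradient term. As in \cite[\S5]{HL22}, this term is absorbed by Andrews' refinement \cite{And07} of the tensor maximum principle. For the mean curvature flow the argument needs no sign for $u$, and we give it in full.

\begin{thm}\label{thm-preserve}
Let $\Om_t$, $t\in[t_0,t_1]$, be a compact solution of \eqref{MCF}. If $S_{ij}\geq0$ at time $t_0$, then $S_{ij}\geq0$ for all $t\in[t_0,t_1]$. The same is true for the inequality $h_{ij}\geq g_{ij}$.
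\end{thm}
\begin{proof}
Fix $L>\max|A|^2$ and $\eps>0$, and put $Q_i^j=S_i^j+\eps e^{Lt}\delta_i^j$. Suppose that $Q$ acquires a null vector for the first time at $(x,\bar t)$. Choose an orthonormal principal frame there with $Qe_1=0$. Then $Q_{kk}=\la'(\ka_k-\ka_1)$. Extend $e_1$ to a time-independent local vector field $\xi$ such that, at $(x,\bar t)$,
\begin{align*}
\nabla_1\xi=-\frac{\nabla\la'}{\la'},\qquad\nabla_k\xi=0\quad(k\geq2).
\end{align*}
The function $\langle Q\xi,\xi\rangle$ is nonnegative for $t\leq\bar t$ and vanishes at $(x,\bar t)$. Since $Qe_1=0$, at this point we get $\partial_tQ_1^1\leq0$, $\nabla_kQ_{11}=0$ and
\begin{align}\label{second}
\Delta Q_{11}+4(\nabla_1Q)(e_1,\nabla_1\xi)+2Q(\nabla_1\xi,\nabla_1\xi)\geq0.
\end{align}
By \eqref{basic},
\begin{align*}
\nabla_kQ_{ij}=\la'\nabla_kh_{ij}+(h_{ij}-\ka_k\delta_{ij})\nabla_k\la'.
\end{align*}
The Codazzi equations and $\nabla_kQ_{11}=0$ now yield, for every $k$,
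\begin{align*}
\nabla_1Q_{1k}=\la'\nabla_kh_{11}=(\ka_k-\ka_1)\nabla_k\la'.
\end{align*}
Set $G=\frac1{\la'}\sum_k(\ka_k-\ka_1)(\nabla_k\la')^2$. Then
\begin{align*}
(\nabla_1Q)(e_1,\nabla_1\xi)=-G,\qquad Q(\nabla_1\xi,\nabla_1\xi)=G,\qquad\nabla^k\la'\,\nabla_kh_{11}=G.
\end{align*}
Thus \eqref{second} says that $\Delta Q_{11}\geq2G$. By \eqref{ev-S} and $S_{11}=-\eps e^{L\bar t}$, we conclude that
\begin{align*}
0\geq\partial_tQ_1^1=\Delta Q_{11}-2G+(L-|A|^2)\eps e^{L\bar t}>0,
\end{align*}
a contradiction. Letting $\eps\to0$ proves the first assertion.

The second assertion is known, and it also follows from the first, because $h_{ij}\geq g_{ij}$ holds if and only if $S_{ij}\geq0$ for every choice of origin. One direction is $|u|<\la'$. For the other, place the origin at distance $\rho$ along the inward normal geodesic from a point of the hypersurface. At that point $u/\la'=\tanh\rho$, and we let $\rho\to\infty$.
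\end{proof}

\begin{prop}\label{prop-monotone}
Let $\Om_t$ be a solution of \eqref{MCF}, not necessarily compact, with $S_{ij}\geq0$. Then the sets $K_t$ in \eqref{def-Kt} are convex, and $K_t\subset K_s$ for $s<t$.
\end{prop}
\begin{proof}
Convexity follows from Lemma \ref{lem-proj}. By \eqref{proj}, the outward normal velocity of $\partial K_t$ is
\begin{align*}
\Big\langle\partial_t(e^{nt}Y),\frac{N}{|N|}\Big\rangle=\frac{e^{nt}}{|N|}\Big(\frac{nu}{\la'}-H\Big)=-\frac{e^{nt}}{\la'|N|}\,g^{ij}S_{ij}\leq0.
\end{align*}
\end{proof}

\section{Curvature estimate and compactness}\label{sec:5}

We combine the auxiliary function of Tso \cite{Tso85} with a cutoff in the manner of Ecker and Huisken \cite{EH91}.

\begin{lem}\label{lem-curv}
Let $\Om_t$, $t\in[t_0,t_1)$, be a compact convex solution of \eqref{MCF} with $B(p,\rho)\subset\Om_t$ for all $t$. Then for every $R>0$,
\begin{align*}
|A|\leq C\big(1+(t-t_0)^{-1/2}\big)\quad\text{on }M_t\cap B(p,R),
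\end{align*}
where $C=C(n,\rho,R,t_1-t_0)$. In particular, the solution extends smoothly beyond $t_1$.
\end{lem}
\begin{proof}
We may take $p$ as the origin and $t_0=0$. Since $u$ is the hyperbolic sine of the distance from $p$ to the tangent hyperplane, convexity gives $u\geq2\delta$ with $\delta=\frac12\sinh\rho$. Let $q=H/(u-\delta)\geq0$. From \eqref{ev-u}, \eqref{ev-H} and $|A|^2\geq H^2/n$, we obtain
\begin{align*}
\heat q&=\frac{2\langle\nabla u,\nabla q\rangle}{u-\delta}+q\Big(-n+\frac{2H\la'-\delta|A|^2}{u-\delta}\Big)\\
&\leq\frac{2\langle\nabla u,\nabla q\rangle}{u-\delta}+2\la'q^2-\frac{\delta^2}{n}q^3.
\end{align*}
Put $\Lambda=1+e^{nt_1}\cosh R$ and $\varphi=\Lambda-e^{nt}\la'$. Then $\varphi\geq1$ on $B(p,R)$, and $\heat\varphi=0$ by \eqref{ev-la}. Where $\varphi>0$, the quantities $\varphi$, $\la'$, $|\nabla\la'|$ and $|\nabla\varphi|$ are at most $\Lambda$. Also $|\nabla u|\leq H\Lambda$ there, by \eqref{basic} and convexity.

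At a positive spatial maximum of $w=q\varphi$ we have $\varphi\nabla q=-q\nabla\varphi$, and so
\begin{align*}
\partial_tw\leq4\Lambda^2q^2+\frac{2\Lambda^2q}{\varphi}-\frac{\delta^2}{n}\varphi q^3=\frac1{\varphi^2}\Big(4\Lambda^2w^2+2\Lambda^2w-\frac{\delta^2}{n}w^3\Big).
\end{align*}
If $w\geq w_0(n,\delta,\Lambda)$, the right-hand side is at most $-\delta^2w^3/(2n\Lambda^2)$. Therefore
\begin{align*}
w\leq\max\Big\{w_0,\frac{\sqrt n\,\Lambda}{\delta\sqrt t}\Big\}.
\end{align*}
The estimate follows, since $|A|\leq H\leq\Lambda w$ on $M_t\cap B(p,R)$.

The domains $\Om_t$ decrease, so for large $R$ this bounds $|A|$ on all of $M_t$ as $t\to t_1$. A closed solution with bounded curvature can be continued \cite{Hui86}.
\end{proof}

\begin{prop}\label{prop-compact}
Let $\Om_t^j$, $t\in[t_j,t_*]$, be compact convex solutions of \eqref{MCF} with $t_j\to-\infty$, all containing a fixed ball $B(p,\rho)$. Then a subsequence converges to closed convex sets $\Om_t\supset B(p,\rho)$, $t<t_*$, and the boundaries converge locally smoothly. If no $\Om_t$ is the whole space, the limit is a convex ancient solution.
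\end{prop}
\begin{proof}
By Lemma \ref{lem-curv} and the standard interior estimates (see \cite{EH91}), the second fundamental forms and all their derivatives are bounded on compact subsets of $\HH^{n+1}\times(-\infty,t_*]$, uniformly in $j$. Take $p$ as the origin. The hypersurfaces are graphs of radial functions $r^j$ on $\Sph^n$, and
\begin{align*}
\sqrt{1+\la^{-2}|Dr^j|^2}=\frac{\la}{u}\leq\frac{\la}{\sinh\rho}.
\end{align*}
Hence, for each $R$, every derivative of $r^j$ in $(\theta,t)$ is bounded on $\{r^j\leq R,\ t\geq-R\}$ independently of large $j$. By the Arzel\`a--Ascoli theorem, a subsequence converges to a continuous function $r^\infty:\Sph^n\times(-\infty,t_*)\to(0,\infty]$. The convergence is locally smooth where $r^\infty$ is finite. The sets $\Om_t=\{r\leq r^\infty(\theta,t)\}$ have the stated properties.
\end{proof}

\section{Static convex ancient solutions}\label{sec:6}

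\subsection{Barriers}
Under the rescaling \eqref{def-Kt}, a shrinking ball with a distant center becomes a long thin ellipsoid. Such balls give a lower barrier at every interior point of a convex set, with a uniform lifetime.

\begin{lem}\label{lem-barrier}
Let $K\subset\R^{n+1}$ be closed and convex with $\B_{r_0}\subset K$. Let $0<\eps<\frac12$ and $y\in(1-2\eps)K$. Then there are a compact set $E\subset\inte K$ and a family $D_t$ as in \eqref{balls}, with $c=\eps r_0/2$, such that
\begin{enumerate}[(i)]
\item $e^{nt}\pi(D_t)\subset E$ whenever $e^{nt}<c$;
\item $B\big(\pi^{-1}(e^{-nt}y),\eps/2\big)\subset D_t$ whenever $e^{nt}\leq\eps^2r_0/4$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $y=|y|\omega$ with $\omega\in\Sph^n$, and put $y^+=y/(1-\eps)\in(1-\eps)K$. Define $b\geq0$ by $ce^b=\max\{c,|y^+|\}$, and let the center of $D_t$ be $p=(\sinh b\,\omega,\cosh b)$. For $z\in\R^{n+1}$ we have
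\begin{align}\label{dist}
e^{nt}\cosh d\big(p,\pi^{-1}(e^{-nt}z)\big)=\cosh b\,\sqrt{e^{2nt}+|z|^2}-\sinh b\,\langle z,\omega\rangle.
\end{align}
So (i) holds with
\begin{align*}
E=\{z:\cosh b\,|z|-\sinh b\,\langle z,\omega\rangle\leq c\}.
\end{align*}

We check that $E$ is a compact subset of $\inte K$. If $b=0$, then $E=\B_c$ and this is clear. Let $b>0$, and write $z\in E$ as $z_1\omega+z^\perp$ with $z^\perp\perp\omega$. Then $-c\leq z_1\leq ce^b=|y^+|$, and
\begin{align*}
|z^\perp|^2=(\cosh b\,|z|-\sinh b\,z_1)^2-(\sinh b\,|z|-\cosh b\,z_1)^2\leq c^2.
\end{align*}
Thus $E$ lies within distance $\sqrt2c<\eps r_0$ of the segment $[0,y^+]\subset(1-\eps)K$. The claim follows from $(1-\eps)K+\B_{\eps r_0}\subset K$.

For (ii), suppose that $e^{nt}\leq\eps c/2$, and take $z=y$ in \eqref{dist}. If $b=0$, the right-hand side is at most $(1-\eps)c+e^{nt}$. If $b>0$, then $|y|=(1-\eps)ce^b$, and the right-hand side is at most
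\begin{align*}
e^{-b}|y|+\frac{e^{2nt}\cosh b}{2|y|}\leq(1-\eps)c+\frac{e^{2nt}}{c}.
\end{align*}
In both cases it is at most $(1-\eps/2)c$. Moving a point by a distance at most $\eps/2$ multiplies $\cosh d(p,\cdot)$ by at most $e^{\eps/2}$. Since $e^{\eps/2}(1-\eps/2)\leq1$, this proves (ii).
\end{proof}

\subsection{The limit set and uniqueness}

\begin{prop}\label{prop-limit}
Let $\Om_t$, $t<T$, be a static convex ancient solution, and let $K=\overline{\bigcup_tK_t}$. Then $K$ is convex, $0\in\inte K$ and $K\neq\R^{n+1}$. If $\B_{r_0}\subset K$, $0<\eps<\frac12$, $t<T$ and $e^{nt}\leq\eps^2r_0/4$, then
\begin{align}\label{inner}
B\big(\pi^{-1}(e^{-nt}y),\eps/2\big)\subset\Om_t\qquad\text{for all }y\in(1-2\eps)K.
\end{align}
\end{prop}
\begin{proof}
By Proposition \ref{prop-monotone} and Lemma \ref{lem-proj}, the sets $K_t$ are convex, contain $0$ in their interior, and increase as $t$ decreases. Hence $K$ is convex and $0\in\inte K$. Each point of $\inte K$ is interior to a simplex with vertices in $\bigcup_tK_t$. Therefore every compact subset of $\inte K$ lies in $\inte K_s$ for all sufficiently negative $s$.

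Apply this to the set $E$ of Lemma \ref{lem-barrier}. By (i), $D_s\subset\inte\Om_s$ for all sufficiently negative $s$. The avoidance principle gives $D_t\subset\Om_t$ as long as both exist, and (ii) gives \eqref{inner}. If $K$ were $\R^{n+1}$, then \eqref{inner} would force $\Om_t=\HH^{n+1}$ for very negative $t$, which is excluded.
\end{proof}

\begin{prop}\label{prop-unique}
Two static convex ancient solutions with the same limit set coincide at all times at which both are defined.
\end{prop}
\begin{proof}
Let $\Om_t$ and $\tilde\Om_t$ have the limit set $K$. Given $\tau>0$, define $\eps$ by $1-2\eps=e^{-n\tau}$. Then
\begin{align*}
e^{nt}\pi(\tilde\Om_{t+\tau})=e^{-n\tau}\tilde K_{t+\tau}\subset(1-2\eps)K.
\end{align*}
By \eqref{inner}, the distance between $\tilde\Om_{t+\tau}$ and $\HH^{n+1}\setminus\inte\Om_t$ is at least $\eps/2$ for all sufficiently negative $t$. Theorem \ref{thm-white} then shows that $\tilde\Om_{t+\tau}\subset\Om_t$ whenever both are defined. Letting $\tau\to0$, we get $\tilde\Om_t\subset\Om_t$. The opposite inclusion follows by symmetry.
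\end{proof}

\subsection{Existence}

\begin{prop}\label{prop-exist}
Let $K\subsetneq\R^{n+1}$ be closed and convex with $0\in\inte K$. Let $K^j$ be convex bodies with smooth boundary that converge locally to $K$ in the Hausdorff sense, and let $t_j\to-\infty$. Let $\Om_t^j$ be the solution of \eqref{MCF} with $\Om_{t_j}^j=\pi^{-1}(e^{-nt_j}K^j)$. Then a subsequence converges to a static convex ancient solution with limit set $K$.
\end{prop}
\begin{proof}
By Lemma \ref{lem-proj} and Theorem \ref{thm-preserve}, each $\Om_t^j$ satisfies $S_{ij}\geq0$ for as long as it exists. By Proposition \ref{prop-monotone},
\begin{align}\label{outer}
e^{nt}\pi(\Om_t^j)\subset K^j.
\end{align}
Fix $r_0>0$ with $\B_{r_0}\subset K$. For any barrier from Lemma \ref{lem-barrier}, we have $E\subset\inte K^j$ when $j$ is large. For such $j$, the avoidance principle gives
\begin{align}\label{barrier-j}
D_t\subset\Om_t^j\quad\text{as long as both exist.}
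\end{align}

First take $y=0$ and $\eps=\frac14$, and define $t_*$ by $e^{nt_*}=r_0/64$. Then \eqref{barrier-j} shows that $B(o,\frac18)\subset\Om_t^j$ for $t\leq t_*$, while the solution exists. On this interval $\Om_t^j$ is static convex by Lemma \ref{lem-proj}, and hence convex. By Lemma \ref{lem-curv}, it exists beyond $t_*$.

Proposition \ref{prop-compact} now provides a limit $\Om_t$, $t<t_*$. From \eqref{outer} we get $K_t\subset K$, so no $\Om_t$ is the whole space. The limit satisfies $S_{ij}\geq0$ and contains $B(o,\frac18)$. It is therefore a static convex ancient solution.

Finally, any $y\in\inte K$ lies in $(1-2\eps)K$ for some $\eps\in(0,\frac12)$. Passing to the limit in \eqref{barrier-j} and using Lemma \ref{lem-barrier}(ii), we find that $y\in K_t$ for all sufficiently negative $t$. Thus the limit set is $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-static}]
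The correspondence is well defined by Proposition \ref{prop-limit} and injective by Proposition \ref{prop-unique}. For surjectivity, apply Proposition \ref{prop-exist} with $K^j$ a smooth convex body within Hausdorff distance $1/j$ of $K\cap\B_j$. Choosing $\eps=2(e^{nt}/r_0)^{1/2}$ in \eqref{inner} gives \eqref{rate} with $C=4r_0^{-1/2}$. The last assertion follows from \eqref{rate} and the inclusion $K_t\subset K$, which holds for all $t$.
\end{proof}

\begin{rem}\label{rem-pinching}
Let $K$ be bounded, and let $t$ be sufficiently negative. By \eqref{rate}, the difference of the outer and inner radii of $\Om_t$ is bounded, and Lemma \ref{lem-proj} gives $\ka_i\geq1-Ce^{2nt}$. Every $X\in M_t$ is within distance $\log2$ of the point $p=\pi^{-1}(\frac12\pi(X))$. By \eqref{inner} with $\eps=\frac14$, we have $B(p,\frac18)\subset\Om_t$. Applying Lemma \ref{lem-curv} on $[t-1,t)$, we get $\ka_i\leq C(n)$.
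\end{rem}

\subsection{The h-convex case}

\begin{proof}[Proof of Theorem \ref{thm-hconvex}]
Let $\Om_t$ be a compact h-convex ancient solution, and choose $p\in\inte\Om_{t_0}$. For $t\leq t_0$ the domain $\Om_t$ contains $p$ in its interior, so it is static convex with respect to $p$. By Proposition \ref{prop-monotone} with origin $p$, it contains a ball about $p$ whose radius tends to infinity as $t\to-\infty$. Hence $o\in\inte\Om_t$ for all sufficiently negative $t$, and then $\Om_t$ is static convex with respect to $o$.

{\bf Necessity.} Let $K$ be the limit set of this solution. Given $y_0\in\partial K$, let $y_t\in\partial K_t$ be the point on the ray through $y_0$. Then $y_t\to y_0$ by \eqref{rate}. A compact h-convex domain has a supporting horoball at each boundary point (see e.g. \cite{ACW21}), and horoballs are the sublevel sets of the functions $\la'-\langle Y,\omega\rangle$ with $\omega\in\Sph^n$. So there are $\omega_t$ and $c_t$ such that
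\begin{align*}
\sqrt{e^{2nt}+|y|^2}-\langle y,\omega_t\rangle\leq c_t\quad\text{on }K_t,
\end{align*}
with equality at $y_t$. Passing to the limit along a sequence $t\to-\infty$, we get $|y|-\langle y,\omega\rangle\leq c$ on $K$, with equality at $y_0$. Here $c>0$ because $0\in\inte K$. This paraboloid contains no point $sy_0$ with $s>1$. Since $y_0$ was arbitrary, $K$ is an intersection of paraboloids.

{\bf Sufficiency.} Suppose that the bounded limit set $K$ is the intersection of the paraboloids with parameters $(\omega_\alpha,c_\alpha)$. Its gauge function is
\begin{align*}
\|y\|_K=\sup_\alpha\frac{|y|-\langle y,\omega_\alpha\rangle}{c_\alpha}.
\end{align*}
On the unit sphere, we can approximate this continuous function uniformly by finite maxima, and then the maxima by $\ell^q$-norms. This gives functions
\begin{align*}
G_j(y,s)=\Big(\sum_{i=1}^{N_j}\Big(\frac{s-\langle y,\omega_{i,j}\rangle}{c_{i,j}}\Big)^{q_j}\Big)^{1/q_j},\qquad s\geq|y|,\quad q_j\geq1,
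\end{align*}
with $G_j(y,|y|)\to\|y\|_K$ uniformly on $\Sph^n$. Choose $t_j\leq-j$ with $e^{nt_j}G_j(0,1)\leq1/j$. Then
\begin{align*}
0\leq G_j\big(y,\sqrt{e^{2nt_j}+|y|^2}\big)-G_j(y,|y|)\leq\frac1j.
\end{align*}
Put $f_j=G_j(Y,\la')$ and $\Om^j=\{f_j\leq e^{-nt_j}\}\subset\HH^{n+1}$. It follows that the sets $K^j=e^{nt_j}\pi(\Om^j)$ are compact for large $j$ and converge to $K$.

Each function $f=\la'-\langle Y,\omega\rangle$ is positive and satisfies $\overline\nabla^2f=f\bar g$ and $|\overline\nabla f|=f$ on $\HH^{n+1}$. The $\ell^q$-norm is convex, increasing and homogeneous of degree one on the positive cone. Hence
\begin{align*}
\overline\nabla^2f_j\geq f_j\bar g,\qquad|\overline\nabla f_j|\leq f_j.
\end{align*}
Since $f_j(o)<e^{-nt_j}$ for $j\geq2$, the boundary of $\Om^j$ is a regular level set. Its principal curvatures are at least $f_j/|\overline\nabla f_j|\geq1$. In particular, $K^j$ is a smooth convex body by Lemma \ref{lem-proj}.

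By Theorem \ref{thm-preserve}, the solutions starting from $\Om^j$ at time $t_j$ stay h-convex. Their limit in Proposition \ref{prop-exist} is an h-convex ancient solution with limit set $K$. By Proposition \ref{prop-unique} it is the solution determined by $K$, and by Theorem \ref{thm-preserve} it stays h-convex for as long as it exists.
\end{proof}

\section{Convex ancient solutions in the hyperbolic plane}\label{sec:7}

In this section $n=1$, all solutions are compact, and $\ka$ is the curvature of $M_t$. By \eqref{ev-H}, the condition $\ka>0$ is preserved. By the strong maximum principle, it holds on every convex ancient solution. Thus the domains $\Om_t$ are strictly convex and strictly decreasing.

The sets $K_t$ need no longer be monotone. We keep the rescaling factor $e^t$, and obtain monotonicity for the measures $m_t$ in \eqref{def-mt} by testing them on half-planes.

\subsection{The area in a half-plane}
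Let $\cH$ be a closed half-plane, with boundary geodesic $\ell$ and ideal arc $I(\cH)\subset\Sph^1$. If $\ell$ meets $\inte\Om_t$, then $\Om_t\cap\cH$ has two corners, and we let $\Theta(\cH,t)$ be the sum of their interior angles. Otherwise we put $\Theta=2\pi$ if $\Om_t\subset\cH$, and $\Theta=0$ if not. In all cases $0\leq\Theta\leq2\pi$.

\begin{lem}\label{lem-area}
Let $\Om_t$ be a solution with $\ka>0$ and maximal time $T$.
\begin{enumerate}[(i)]
\item We have $\partial_tm_t(\cH)=-e^t\Theta(\cH,t)$. In particular, for $s<t$,
\begin{align}\label{area-ineq}
m_s(\cH)-2\pi e^t\leq m_t(\cH)\leq m_s(\cH).
\end{align}
\item The total mass is $m_t(\HH^2)=2\pi(e^T-e^t)$.
\item If $\Om_t$ contains a point $x\in\cH$ with $d(x,\ell)\geq1$, then $m_s(\cH)\geq e^{t-1}$ for every time $s\leq t-1$ at which the solution is defined.
\end{enumerate}
\end{lem}
\begin{proof}
The first variation of area and the Gauss--Bonnet theorem give
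\begin{align}\label{GB}
-\frac{d}{dt}|\Om_t\cap\cH|=\int_{M_t\cap\cH}\ka\,ds=|\Om_t\cap\cH|+\Theta(\cH,t),
\end{align}
which proves (i). In the same way, $\partial_tm_t(\HH^2)=-2\pi e^t$. If $|\Om_t|$ did not tend to zero as $t\to T$, the convex set $\bigcap_t\Om_t$ would contain a ball, contradicting Lemma \ref{lem-curv}. This proves (ii).

For (iii), we claim that \eqref{GB} is at least $\pi/2$ at each time $t'\in[t-1,t]$. This is clear if $\Om_{t'}\subset\cH$. Otherwise, $\Om_{t'}\cap\cH$ contains the triangle with apex $x$ and base $\Om_{t'}\cap\ell$. Let $\gamma$ be the angle at $x$. The area of the triangle plus its two base angles is $\pi-\gamma$, so \eqref{GB} is at least $\pi-\gamma$. The whole of $\ell$ is seen from $x$ under the angle
\begin{align*}
2\arcsin\frac1{\cosh d(x,\ell)}\leq2\arcsin\frac1{\cosh1}<\frac\pi2,
\end{align*}
and the claim follows. Hence $|\Om_{t-1}\cap\cH|\geq\pi/2>1$, and (iii) follows from \eqref{area-ineq}.
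\end{proof}

\begin{prop}\label{prop-measure}
For a compact convex ancient solution, $m_t$ converges weakly as $t\to-\infty$ to a measure $m$ on $\Sph^1$ with mass $2\pi e^T$ and without atoms. For every half-plane $\cH$ and every $t<T$,
\begin{align}\label{sandwich}
m(I(\cH))-2\pi e^t\leq m_t(\cH)\leq m(I(\cH)).
\end{align}
\end{prop}
\begin{proof}
The total mass of $m_t$ tends to $2\pi e^T$, while the mass of each bounded set tends to zero. So weak subsequential limits exist, and each is a measure $m$ on $\Sph^1$ with mass $2\pi e^T$. By \eqref{area-ineq}, $m_t(\cH)$ has a limit as $t\to-\infty$. This limit equals $m(I(\cH))$, and \eqref{sandwich} holds, whenever the endpoints of $I(\cH)$ are not atoms of $m$. Thus two subsequential limits agree on all arcs with endpoints outside a countable set, and so they coincide.

Let $\zeta\in\Sph^1$ and $t<T$. Since $\Om_t$ is compact, there is a half-plane $\cH$ disjoint from $\Om_t$ such that $I(\cH)$ contains $\zeta$ and its endpoints are not atoms. Then \eqref{sandwich} gives $m(\{\zeta\})\leq2\pi e^t$. Letting $t\to-\infty$, we see that $m$ has no atoms. Hence \eqref{sandwich} holds for every $\cH$.
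\end{proof}

\subsection{Uniqueness}

\begin{prop}\label{prop-plane-unique}
Two compact convex ancient solutions with the same limit measure coincide.
\end{prop}
\begin{proof}
Let $\Om_t$ and $\tilde\Om_t$ be the solutions. By Proposition \ref{prop-measure} they have the same maximal time $T$, and so they enclose equal areas at each time. By \eqref{sandwich}, the function
\begin{align*}
Z(\cH,t)=m_t(\cH)-\tilde m_t(\cH)
\end{align*}
satisfies $|Z|\leq2\pi e^t$. Fix $t_1<T-\log2$, so that $2\pi e^t<m_t(\HH^2)$ for $t\leq t_1$. We show that $Z\leq0$ for $t\leq t_1$.

Suppose not. Then, for small $\eps>0$, the function $Z-\eps e^t$ has a positive supremum over all half-planes and all $t\leq t_1$. Since $Z\leq2\pi e^t$, only a compact time interval is relevant. On such an interval both solutions lie in a fixed ball, and $Z=0$ if $\ell$ misses this ball. So the supremum is attained at some $(\cH,\bar t)$, where
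\begin{align}\label{max}
Z>0,\qquad\partial_tZ\geq\eps e^{\bar t}>0.
\end{align}
We now work at time $\bar t$ and omit it from the notation.

{\bf Step 1.} {\em The two chords on $\ell$ coincide.} Parametrize $\ell$ by arclength $s$. The normal variations of $\ell$ through geodesics are the linear combinations of $e^s$ and $e^{-s}$. Since the first variation of $Z$ vanishes,
\begin{align*}
\int_{\Om\cap\ell}e^{\pm s}\,ds=\int_{\tilde\Om\cap\ell}e^{\pm s}\,ds.
\end{align*}
If these integrals are zero, then $\ell$ meets the interior of neither domain. In that case $Z>0$ forces $Z=m_{\bar t}(\HH^2)>2\pi e^{\bar t}$, which is impossible. So both chords have positive length. An interval $[s_1,s_2]$ of positive length is determined by $e^{s_2}-e^{s_1}$ and $e^{-s_1}-e^{-s_2}$, because their quotient is $e^{s_1+s_2}$. Hence the two chords have the same endpoints $x_1$ and $x_2$. By strict convexity, both curves cross $\ell$ transversally at these points.

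{\bf Step 2.} {\em Comparison of the angles.} Rotate $\ell$ about $x_1$ by a small angle $\vartheta$, so that the chord moves into $\cH$ for $\vartheta>0$. Let $\cH_\vartheta$ be the rotated half-plane, and let $\varrho(\vartheta)$ and $\tilde\varrho(\vartheta)$ be the lengths of the new chords. These functions are smooth near $0$, and $\varrho(0)=\tilde\varrho(0)$. In polar coordinates about $x_1$,
\begin{align*}
Z(\cH_\vartheta)=Z(\cH)-e^{\bar t}\int_0^\vartheta(\cosh\varrho-\cosh\tilde\varrho)\,d\vartheta'.
\end{align*}
This is maximal at $\vartheta=0$, so $\partial_\vartheta\varrho(0)\geq\partial_\vartheta\tilde\varrho(0)$. The interior angle $\beta\in(0,\pi)$ of $\Om\cap\cH$ at $x_2$ satisfies
\begin{align*}
\cot\beta=-\frac{\partial_\vartheta\varrho(0)}{\sinh\varrho(0)},
\end{align*}
and similarly for $\tilde\Om$. Therefore $\beta\geq\tilde\beta$. Rotating about $x_2$ gives the same inequality for the angles at $x_1$.

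By Lemma \ref{lem-area}(i), it follows that $\partial_tZ=-e^{\bar t}(\Theta-\tilde\Theta)\leq0$. This contradicts \eqref{max}. So $Z\leq0$ for $t\leq t_1$, and $Z=0$ by symmetry. In particular, a half-plane misses $\inte\Om_t$ if and only if it misses $\inte\tilde\Om_t$. By convexity, $\Om_t=\tilde\Om_t$ for $t\leq t_1$. Forward uniqueness for closed curves completes the proof.
\end{proof}

\subsection{Existence}

\begin{prop}\label{prop-plane-exist}
Every nonzero finite Borel measure $m$ on $\Sph^1$ without atoms is the limit measure of a compact convex ancient solution.
\end{prop}
\begin{proof}
Let $\psi$ be a smooth positive function on $\Sph^1$, and consider the domains $\{\cosh r\leq e^{-t}\psi(\theta)\}$ as $t\to-\infty$. Their area measures, multiplied by $e^t$, converge weakly to $\psi\,d\theta$. Their boundaries are radial graphs on which $r\to\infty$ uniformly while $r_\theta$ and $r_{\theta\theta}$ stay bounded. Hence the curvature
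\begin{align*}
\ka=\frac{\la^2\la'+2\la'r_\theta^2-\la r_{\theta\theta}}{(\la^2+r_\theta^2)^{3/2}}
\end{align*}
tends to $1$ uniformly. Approximating $m$ weakly by measures $\psi\,d\theta$ and taking a diagonal sequence, we obtain times $t_j\to-\infty$ and smooth compact domains $\Om^j$ with $\ka>0$ such that $e^{t_j}\operatorname{Area}|_{\Om^j}\to m$ weakly on $\overline{\HH}{}^2$.

Let $\Om_t^j$ be the solution starting from $\Om^j$ at time $t_j$, with measures $m_t^j$. Since $m$ has no atoms,
\begin{align}\label{initial}
m_{t_j}^j(\cH)\to m(I(\cH))\quad\text{for every half-plane }\cH.
\end{align}
Fix $t_*$ with $2\pi e^{t_*}<m(\Sph^1)$. By Lemma \ref{lem-area}(ii), for large $j$ the solution exists beyond $t_*$, and $|\Om_{t_*}^j|$ has a positive lower bound independent of $j$.

We claim that for each $t\leq t_*$ the domains $\Om_t^j$ lie in a bounded set independent of large $j$. As $m$ has no atoms, there are half-planes $\cH_1,\dots,\cH_N$ with $m(I(\cH_i))<e^{t-1}$ such that the interiors of the arcs $I(\cH_i)$ cover $\Sph^1$. By \eqref{initial} and Lemma \ref{lem-area}(iii), for large $j$ the domain $\Om_t^j$ misses each of the sets
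\begin{align*}
\{x\in\cH_i:d(x,\partial\cH_i)\geq1\}.
\end{align*}
These sets cover the complement of a bounded set, which proves the claim.

By the Blaschke selection theorem, a subsequence of $\Om_{t_*}^j$ converges to a compact convex set of positive area. Along this subsequence, the domains $\Om_t^j$ with $t\leq t_*$ eventually contain a fixed ball. Proposition \ref{prop-compact} yields a convex ancient solution $\Om_t$, $t<t_*$, which is compact by the claim. Taking $s=t_j$ in \eqref{area-ineq} and using \eqref{initial}, we see that it satisfies \eqref{sandwich} with the given measure $m$. So its limit measure agrees with $m$ on all arcs, and therefore equals $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-plane}]
In view of Propositions \ref{prop-measure}, \ref{prop-plane-unique} and \ref{prop-plane-exist}, it remains to identify $\bigcup_t\Om_t$. A point $x$ is interior to the convex hull of the support of $m$ if and only if
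\begin{align}\label{hull}
m(I(\cH))>0\quad\text{for every half-plane $\cH$ with }x\in\partial\cH.
\end{align}
If $x\in\Om_t$, then $x\in\inte\Om_s$ for $s<t$, and \eqref{hull} follows from \eqref{sandwich}.

Conversely, assume \eqref{hull}. The half-planes in question form a compact family, and $m(I(\cH))$ is continuous in $\cH$ because $m$ has no atoms. So $m(I(\cH))\geq c$ on this family for some $c>0$. If $2\pi e^t<c$, then \eqref{sandwich} shows that each of these half-planes meets $\inte\Om_t$. Since $\Om_t$ is convex, it contains $x$. This completes the proof of Theorem \ref{thm-plane}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{And07} B. Andrews, {\em Pinching estimates and motion of hypersurfaces by curvature functions}, J. Reine Angew. Math. {\bf 608} (2007), 17--33.

\bibitem{AB11} B. Andrews and P. Bryan, {\em A comparison theorem for the isoperimetric profile under curve-shortening flow}, Comm. Anal. Geom. {\bf 19} (2011), 503--539.

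\bibitem{AC17} B. Andrews and X. Chen, {\em Curvature flow in hyperbolic spaces}, J. Reine Angew. Math. {\bf 729} (2017), 29--49.

\bibitem{ACW21} B. Andrews, X. Chen and Y. Wei, {\em Volume preserving flow and Alexandrov--Fenchel type inequalities in hyperbolic space}, J. Eur. Math. Soc. {\bf 23} (2021), 2467--2509.

\bibitem{ADS20} S. Angenent, P. Daskalopoulos and N. Sesum, {\em Uniqueness of two-convex closed ancient solutions to the mean curvature flow}, Ann. of Math. {\bf 192} (2020), 353--436.

\bibitem{BH26} S. Bi and Y. Hu, {\em A Reilly approach to weighted curvature integral inequalities in hyperbolic space}, arXiv:2611.02882.

\bibitem{BLT20} T. Bourni, M. Langford and G. Tinaglia, {\em Convex ancient solutions to curve shortening flow}, Calc. Var. Partial Differential Equations {\bf 59} (2020), Paper 133.

\bibitem{BC19} S. Brendle and K. Choi, {\em Uniqueness of convex ancient solutions to mean curvature flow in $\R^3$}, Invent. Math. {\bf 217} (2019), 35--76.

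\bibitem{BW14} S. Brendle and M.-T. Wang, {\em A Gibbons--Penrose inequality for surfaces in Schwarzschild spacetime}, Comm. Math. Phys. {\bf 330} (2014), 33--43.

\bibitem{BIS16} P. Bryan, M. N. Ivaki and J. Scheuer, {\em On the classification of ancient solutions to curvature flows on the sphere}, arXiv:1604.01694.

\bibitem{BL16} P. Bryan and J. Louie, {\em Classification of convex ancient solutions to curve shortening flow on the sphere}, J. Geom. Anal. {\bf 26} (2016), 858--872.

\bibitem{dST22} F. N. da Silva and K. Tenenblat, {\em Soliton solutions to the curve shortening flow on the 2-dimensional hyperbolic space}, Rev. Mat. Iberoam. {\bf 38} (2022).

\bibitem{DHS10} P. Daskalopoulos, R. Hamilton and N. Sesum, {\em Classification of compact ancient solutions to the curve shortening flow}, J. Differential Geom. {\bf 84} (2010), 455--464.

\bibitem{EH91} K. Ecker and G. Huisken, {\em Interior estimates for hypersurfaces moving by mean curvature}, Invent. Math. {\bf 105} (1991), 547--569.

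\bibitem{HL22} Y. Hu and H. Li, {\em Geometric inequalities for static convex domains in hyperbolic space}, Trans. Amer. Math. Soc. {\bf 375} (2022), 5587--5615; arXiv:2105.03911.

\bibitem{Hui86} G. Huisken, {\em Contracting convex hypersurfaces in Riemannian manifolds by their mean curvature}, Invent. Math. {\bf 84} (1986), 463--480.

\bibitem{HS15} G. Huisken and C. Sinestrari, {\em Convex ancient solutions of the mean curvature flow}, J. Differential Geom. {\bf 101} (2015), 267--287.

\bibitem{HW15} P.-K. Hung and M.-T. Wang, {\em Inverse mean curvature flows in the hyperbolic 3-space revisited}, Calc. Var. Partial Differential Equations {\bf 54} (2015), 119--126.

\bibitem{LXZ21} L. Lei, H. Xu and E. Zhao, {\em Ancient solution of mean curvature flow in space forms}, Trans. Amer. Math. Soc. {\bf 374} (2021), 2359--2381.

\bibitem{ST26} A. Sobnack and P. M. Topping, {\em The Harnack inequality without convexity for curve shortening flow}, arXiv:2601.13767.

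\bibitem{TY21} P. M. Topping and H. Yin, {\em Smoothing a measure on a Riemann surface using Ricci flow}, arXiv:2107.14686.

\bibitem{Tso85} K. Tso, {\em Deforming a hypersurface by its Gauss--Kronecker curvature}, Comm. Pure Appl. Math. {\bf 38} (1985), 867--882.

\bibitem{Wang11} X.-J. Wang, {\em Convex solutions to the mean curvature flow}, Ann. of Math. {\bf 173} (2011), 1185--1239.

\bibitem{Whi24} B. White, {\em The avoidance principle for noncompact hypersurfaces moving by mean curvature flow}, Calc. Var. Partial Differential Equations {\bf 63} (2024).

\bibitem{WX22} E. Woolgar and R. Xie, {\em Self-similar curve shortening flow in hyperbolic 2-space}, Proc. Amer. Math. Soc. {\bf 150} (2022), 1301--1319.

\bibitem{Xu26} B. Xu, {\em Alexandrov--Fenchel inequalities for weighted curvature integrals in space forms}, arXiv:2610.40087.

\end{thebibliography}
\end{document}
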